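# The Minimax Swap Regret of Multi-Armed Bandits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the swap regret of a learner who chooses among $K$ arms for $T$ rounds and sees only the reward of the arm she plays. For long horizons the known bounds, $\tilde\Omega(\sqrt{KT})$ and $O(K\sqrt T)$, are a factor of about $\sqrt K$ apart. We determine the minimax swap regret against adaptive adversaries up to universal constants, for all $T\ge K$. For $T\ge K^2\log K$ it is
$$\Theta\Big(K\sqrt T\cdot\frac{\log\log K}{\sqrt{\log K}}\Big),$$
so neither known bound is tight. First, we use nested cells of arms with identical histories to make the regrets of about $K$ separate bandit problems add up. Second, we show that every adversary loses a nearly logarithmic factor in doing so, which gives the matching upper bound. Finally, we show that the lower bound holds for oblivious adversaries up to a factor $\sqrt{\log\log K}$.

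## 1 Introduction

A learner who faces strategic agents has reason to ask for more than low external regret. A seller, for instance, may do as well as every fixed price and still find that she should have charged 12 on all the days when she charged 10. *Swap regret* measures the total gain from such corrections. Players with low swap regret converge to the set of correlated equilibria [FV97, HM00], and an opponent cannot extract much more than his Stackelberg value from them [DSS19]. In these applications the learner usually sees only the payoff of the action she took.

The cost of this *bandit* feedback has been open since the work of Blum and Mansour [BM07] and Stoltz [S05]. To our knowledge, the best bounds for long horizons are those of Ito [I20]: an upper bound of $O(K\sqrt T)$, and a lower bound of order $\sqrt{KT\log K}$ that already holds with full information. It was therefore possible that bandit feedback costs nothing. Define
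$$r_1=\frac{T\log\log K}{\log (T/K)+\log\log K},\qquad r_2=\frac{K\sqrt T\,\log\log K}{\sqrt{\log K}}.$$
We prove that the minimax swap regret is $\Theta(\min\{r_1,r_2\})$. The two rates cross at $T\asymp K^2\log K$.

**Our Contributions.**

- We give a construction in which every arm, except a hidden one, is worse in expectation than its image under a single swap function. As a by-product, it yields a tight full-information lower bound for short horizons (Sec. 3).
- We prove the upper bound $O(\min\{r_1,r_2\})$. In particular, $K\sqrt T$ can be improved for every horizon (Sec. 4).
- We prove a matching lower bound. For long horizons it exceeds the previous one by a factor $K^{1/2-o(1)}$, even for oblivious adversaries (Sec. 5).

**Our Techniques.**

- Our construction resembles the nested partitioning of Chen, Liu and Podimata [CLP20]. They cut the action space into cells whose members share one history. In their lower bound, each phase shrinks the current cell while one comparator survives all the cuts. The regrets of the phases then add up, and the number of phases is the logarithm of a volume ratio.
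- One chain of cells gives only logarithmically many phases. A swap function, however, can also use the *discarded* arms. We send the arms discarded at each cut to a new arm, which has its own chain of cells. Recursing gives order $K$ phases at depth $O(\log K/\log\log K)$, and we put a fresh $\Theta(K)$-armed bandit problem in each.
- The upper bound rests on a converse. A posterior can be refined only polylogarithmically often, so the adversary cannot avoid this depth. As in [CLP20], we bound a variance term involving observation probabilities by splitting it into regions.

**Related Work.** For bandit feedback, [BM07] obtained $O(K^{3/2}\sqrt{T\log K})$, [S05] obtained $O(K\sqrt{T\log K})$, and [I20] removed the logarithm. Jin et al. [JLWY21] gave a high-probability $\tilde O(K\sqrt T)$ bound.

Dagan et al. [DDFG24] and Peng and Rubinstein [PR24] showed that with full information, $(\log K/\varepsilon)^{O(1/\varepsilon)}$ rounds suffice for average swap regret $\varepsilon$. The first paper also has a bandit version that costs an extra factor of $K$. Our upper bound $O(r_1)$ is thus essentially theirs, and we prove it only for completeness. Both papers give full-information lower bounds of order $T/\mathrm{polylog}(T)$ for short horizons. From them we borrow the traversal of a tree whose rewards grow with depth, and the use of random early stopping.

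Playing a stationary distribution is standard [HM00, BM07]. The Bayesian method of Sec. 4 comes from [RV16, BDKP15], and its use with power potentials from [LS19].

## 2 Model and Preliminaries

**Interaction Protocol.** The following is repeated for $t\in[T]$.

> **Protocol 1: Learner–Adversary Interaction at Round $t$**
> 1. The adversary selects a reward vector $g_t\in[0,1]^K$.
> 2. The learner, who does not see $g_t$, draws an arm $I_t\in[K]$.
> 3. The learner receives and observes $g_t(I_t)$.

Both players may randomize. An *adaptive* adversary may use $I_1,\dots,I_{t-1}$ in choosing $g_t$, and an *oblivious* one may not.

**Definition 2.1 (Swap Regret).** For $\phi:[K]\to[K]$, let
$$\mathcal R_\phi(T)=\mathbb E\sum_{t\in[T]}\big(g_t(\phi(I_t))-g_t(I_t)\big).$$
The swap regret is $\max_\phi\mathcal R_\phi(T)$. The external regret is the maximum over constant maps $\phi$. We write $V(K,T)$ and $V^{\rm obl}(K,T)$ for the minimax swap regret against adaptive and oblivious adversaries.

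Logarithms are natural, and all implied constants are universal. We assume that $K$ exceeds a universal constant, since for bounded $K\ge2$ the rate $\Theta(\sqrt T)$ is classical. Besides textbook facts, we use one published result: for $T\ge K\ge2$, every learner has external regret $\Omega(\sqrt{KT})$ against some oblivious adversary [ACFS02].

**Model Comparison with Other Works.** As in the bandit guarantee of [BM07], the maximum in Def. 2.1 is outside the expectation. Moving it inside can only increase the regret, so our lower bounds hold for that notion too. Combined with [JLWY21], they determine it up to logarithmic factors for $T\ge K^2$. Our upper bound is claimed only for Def. 2.1.

## 3 Swap versus External Regret

With full information, the external regret is $O(\sqrt{T\log K})$. Our construction shows that the swap regret stays almost linear until $T$ is of order $K$. Full proofs for this section are in Appendix A.

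**Theorem 3.1.** *There is a constant $c_0>0$ such that, for $2\le T\le c_0K$, every learner has swap regret*
$$\Omega\Big(\frac{T\log\log K}{\log T+\log\log K}\Big)$$
*against some oblivious adversary, even if she observes all of $g_t$ after each round.*

This matches the upper bound of [DDFG24, PR24]. The construction uses the following tree.

**Lemma 3.2.** *There are constants $c_0\in(0,1/8]$ and $C_0$ with the following property. For $2\le n\le c_0K$, there are an ordered tree with $n$ leaves, all at depth $D\le C_0(1+\log n/\log\log K)$, and positive integers $A_1,\dots,A_D$, such that*
$$\sum_{h=1}^D\frac1{A_h}\le\frac18,\qquad \#\{\text{nodes}\}+\sum_{w\text{ internal}}A_{h(w)}^{\,b(w)-1}\le \frac K2 .$$
*Here $h(w)$ is the height of $w$ and $b(w)$ is its number of children.*

The other parameters are a gap $\varepsilon\le1/(4D)$, an integer $R\ge1$ with $4^{-R}\ge\varepsilon$, a phase length $\tau$, and a scale $\Delta\le1/10$.

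**Arms.** Every node of the tree is an arm. Every internal node $w$ also owns a *cell* $S^w_1$ of $A_{h(w)}^{b(w)-1}$ further arms. The remaining $m\ge K/2$ arms form the *pool*. A node of height $h$ lies in *layer* $2h$, and the arms of its cell lie in layer $2h-1$.

**Hidden Variables.** Before the game, the adversary draws the following independently.

- For each internal node $w$, with $b=b(w)$, he draws nested cells $S^w_1\supset\dots\supset S^w_b$. Each is a uniformly random subset of the previous one, smaller by a factor $A_{h(w)}$. Thus $S^w_b$ is a single arm. Put $S^w_{b+1}=\emptyset$.
- For each leaf $v$, he draws *prizes* $J_{v,1},\dots,J_{v,R}$, each uniform in the pool.
- For each leaf $v$, he draws $\sigma_v\in[R]\cup\{\infty\}$, with $\mathbb P(\sigma_v=r)=4^{-r}$ for $r\in[R]$.

**The Swap Function.** The hidden variables determine $\phi$:

| Arm | Image under $\phi$ |
|---|---|
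| pool arm | the root |
| internal node $w$ | the arm in $S^w_{b(w)}$ |
| arm in $S^w_k\setminus S^w_{k+1}$ | the $k$-th child of $w$ |
| leaf $v$ | $J_{v,\sigma_v}$ if $\sigma_v<\infty$, and $v$ otherwise |

**Rewards.** The leaves are visited from left to right. Leaf $v$ receives phases $(v,1),\dots,(v,R)$ of $\tau$ rounds each. During these phases, $v$ and its ancestors are *active*. If the active child of an ancestor $w$ is its $k$-th child, the arms of $S^w_k$ are active too. In phase $(v,r)$, each arm has a *score*:

- The prize $J_{v,r}$ has score $4$, and the other pool arms have score $0$.
- An inactive arm in layer $l$ has score $-1-l\varepsilon\in[-3/2,-1]$.
- An active arm in layer $l$ has score $z_l$, where
$$z_{2D}=1,\qquad z_{2h-1}=z_{2h}+\varepsilon,\qquad z_{2h-2}=z_{2h-1}+\varepsilon+4/A_h .$$

By Lemma 3.2, every $z_l$ lies in $[1,2]$.

Phase $(v,r)$ is *void* if $\sigma_v<r$. Rounds after the last phase are also void. In a void round all rewards equal $1/2$. In any other round, called *live*, arm $i$ has mean reward $1/2+\Delta\cdot\mathrm{score}_t(i)$. Pool rewards are independent Bernoulli variables, and all other rewards equal their means.

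Let $\mathrm{gain}_t=\mathrm{score}_t(\phi(I_t))-\mathrm{score}_t(I_t)$. Averaged over the hidden variables,
$$\mathbb E\,\mathcal R_\phi(T)=\Delta\cdot\mathbb E\sum_{t\text{ live}}\mathrm{gain}_t. \tag{1}$$
Some value of the hidden variables does at least as well as the average. So (1) is a lower bound on the learner's worst-case swap regret.

The variables *exposed* at round $t$ are the prizes, the active cells and the indicators $\mathbb 1\{\sigma_v<r\}$ of all phases begun so far. Let $\mathcal G_t$ be generated by these, by $g_1,\dots,g_{t-1}$, and by $I_1,\dots,I_t$.

**Lemma 3.3.** *If round $t$ is live and $I_t$ is not in the pool, then $\mathbb E[\mathrm{gain}_t\mid\mathcal G_t]\ge\varepsilon$.*

*Proof Sketch.* An active internal node is mapped to the arm that survives all cuts of its cell. That arm is active and slightly better. The learner cannot identify it, because all arms of the current cell have the same history. Whichever of them she plays is likely to be discarded at the next cut, and is then mapped to the active child, which is better still. The active leaf is beaten by the prize. ∎

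The learner's only escape is to find the prize. Theorem 3.1 follows by changing the prize in every round. With bandit feedback, a prize can stay in place much longer, as we show in Sec. 5.

## 4 The Circulator Algorithm

In this section we prove the upper bound. The full proof is in Appendix B.

**Theorem 4.1.** *For all $T\ge K$, we have $V(K,T)=O(\min\{r_1,r_2\})$.*

**Algorithm Overview.** By the minimax theorem, it suffices to play against a known prior over pairs consisting of an adversary with binary rewards and a swap function $\phi$ (Lem. B.1). Let $\mathcal F_t$ be generated by the learner's actions and observations before round $t$. The posterior of $\phi$ defines a Markov chain on the arms, and Circulator plays according to this chain. Let $u$ be the uniform distribution on $[K]$, written as a row vector.

> **Algorithm 2: Circulator**
>
> For $t=1,\dots,T$:
> 1. Compute the stochastic matrix $Q_t(i,j)=\mathbb P(\phi(i)=j\mid\mathcal F_t)$.
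> 2. In *long mode*, choose a distribution $p_t$ with $p_tQ_t=p_t$. In *short mode* with parameter $L$, set $p_t=\frac1L\sum_{k=0}^{L-1}uQ_t^k$.
> 3. Draw $I_t\sim p_t$ and observe $g_t(I_t)$.

*Proof Sketch of Theorem 4.1.* Short mode gives $r_1$, so consider long mode. The regret decomposes over pairs $(i,j)$, weighted by the flow $p_t(i)Q_t(i,j)$. Information about such a pair arrives with probability $p_t(j)$.

We first show that only *critical* pairs can cause regret close to $K\sqrt T$. Up to logarithmic factors, these have $p_t(i)\approx1$ and $p_t(j)\approx1/K$. After a critical transition, the chain is therefore spread out.

Next, $Q_t$ is a martingale, so its entrywise maximum over time has polylogarithmic row sums. Hence, over the whole game, few arms can collect much mass from a spread-out start within $L\asymp\log K/\log\log K$ steps. Those arms contribute little regret. Critical transitions out of the other arms are typically $L$ steps apart, so their total flow is $O(1/L)$. The information available about them is $O(K^2\log\log K)$, and Cauchy–Schwarz gives $r_2$. ∎

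The passage through the minimax theorem makes this an information-theoretic bound. We do not give an efficient algorithm that attains it.

## 5 Lower Bound

We now show that Theorem 4.1 is tight. The full proof is in Appendix C.

**Theorem 5.1.** *For all $T\ge K$,*
$$V(K,T)=\Omega(\min\{r_1,r_2\}),\qquad V^{\rm obl}(K,T)=\Omega\Big(\min\Big\{r_1,\ \frac{r_2}{\sqrt{\log\log K}}\Big\}\Big).$$

*Proof Sketch.* For long horizons, use the construction of Sec. 3 with
$$n\asymp K,\qquad \varepsilon\asymp\frac{\log\log K}{\log K},\qquad R\asymp\log\log K.$$
A play outside the pool costs $\varepsilon\Delta$. A pool play that misses the prize costs $\Delta$, and finding the prize takes about $K/\Delta^2$ such plays. With $\tau\asymp K/(\varepsilon\Delta^2)$, a live phase therefore costs order $\varepsilon\Delta\tau$ whether or not the learner searches. Solving $nR\tau\asymp T$ for $\Delta$ gives regret $\varepsilon\Delta T\asymp K\sqrt{\varepsilon RT}\asymp r_2$.

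It remains to stop a learner who finds the prize from earning back her losses. The adaptive adversary voids the rest of the phase. The oblivious adversary never reuses a prize, and $\phi$ usually maps a prize to itself. This second remedy allows only $O(K)$ phases, which costs the factor $\sqrt{\log\log K}$. ∎

Whether oblivious adversaries really lose this last factor remains open.

## A Appendix for Section 3

**Proof of Lemma 3.2.** Given integers $B_1,B_2,\ldots\ge2$, build the tree upward from its $n$ leaves. Split the nodes of height $h-1$ into consecutive blocks of size $B_h$, the last possibly smaller, and give each block a parent. Stop when one node remains.

Put $x_h=B_1\cdots B_h$. There are $\lceil n/x_h\rceil$ nodes of height $h$, and $D$ is the least $h$ with $x_h\ge n$. The number of arms used is at most
$$n+\sum_{h=1}^D\Big(\frac n{x_h}+1\Big)A_h^{B_h}. \tag{2}$$

If $n\le\sqrt K$, take $B_h=\lceil\sqrt{\log K}\rceil$ and $A_h=8\lceil\log K\rceil$. Then $D\le1+2\log n/\log\log K\le\log K$, so $\sum_h1/A_h\le1/8$. Since $A_h^{B_h}=K^{o(1)}$, the quantity (2) is at most $K^{1/2+o(1)}\le K/2$.

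If $n>\sqrt K$, take $B_h=\lceil\sqrt h\rceil+1$ and $A_h=16h^2$. Again $\sum_h1/A_h\le1/8$. Since $x_h\ge\sqrt{h!}$, we have
$$D=O(\log K/\log\log K)=O(\log n/\log\log K).$$
Moreover $A_h^{B_h}=e^{O(\sqrt h\log 2h)}$. Hence $C'=\sum_{h\ge1}A_h^{B_h}/x_h$ is a finite constant, and $\sum_{h\le D}A_h^{B_h}=K^{o(1)}$. So (2) is at most $(1+C')n+K^{o(1)}$, which is at most $K/2$ for $c_0=1/(8+8C')$. ∎

**Proof of Lemma 3.3.** The play up to and including the choice of $I_t$ depends on the hidden variables only through the exposed ones. So the law of the hidden variables given $\mathcal G_t$ is their law given the exposed variables. There are five cases.

1. *$I_t$ is inactive and not a leaf.* If it lies in layer $l$, its image lies in layer $l-1$ and has score at least $-1-(l-1)\varepsilon$. The gain is at least $\varepsilon$.

2. *$I_t$ is an inactive leaf $v$.* The gain is at least $1$ if $\sigma_v<\infty$, and is $0$ otherwise. If $v$ is yet to be visited, then $\sigma_v<\infty$ with conditional probability at least $1/4$. If $v$ has been visited, exactly $\min\{\sigma_v,R\}$ is exposed. The conditional probability is then either $1$ or $\mathbb P(\sigma_v=R\mid\sigma_v\ge R)\ge4^{-R}$. In all cases it is at least $\varepsilon$.

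3. *$I_t$ is an active internal node $w$.* Its image belongs to every $S^w_k$ with $k\le b(w)$, so it is active. The gain is $\varepsilon$.

4. *$I_t$ lies in an active cell $S^w_k$, with $h(w)=h$.* It belongs to $S^w_{k+1}$ with conditional probability at most $1/A_h$. Otherwise its image is the active child of $w$. Scores outside the pool differ by at most $4$. The expected score of the image is therefore at least $z_{2h-2}-4/A_h=z_{2h-1}+\varepsilon$.

5. *$I_t$ is the active leaf $v$, in phase $(v,r)$.* All that is exposed about $\sigma_v$ is that $\sigma_v\ge r$. The gain is at least $2$ if $\sigma_v=r$, at least $-2$ if $r<\sigma_v\le R$, and $0$ if $\sigma_v=\infty$. Its conditional expectation is at least
$$\frac{2\cdot4^{-r}-\frac23\cdot4^{-r}}{\mathbb P(\sigma_v\ge r)}\ge4^{-r}\ge\varepsilon .\qquad∎$$

This proof does not use the values of $\phi$ on the pool. It remains valid if the prizes are drawn without replacement. It also remains valid if further rounds are voided based on the current prize and past actions. Appendix C uses both variants.

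**Proof of Theorem 3.1.** Take $n=T$, $R=\tau=1$, $\varepsilon=1/(4D)$ and $\Delta=1/10$. All rounds are live, and the adversary is oblivious. Lemma 3.3 applies with full information, because $\mathcal G_t$ contains all past reward vectors. The prize of round $t$ is independent of $I_t$, so a pool play has expected gain $1-4/m\ge\varepsilon$. By (1), the swap regret is at least $T/(40D)$. ∎

## B Appendix for Section 4

### B.1 Auxiliary Lemmas

**Lemma B.1.** *Consider priors over pairs consisting of a deterministic adaptive adversary with rewards in $\{0,1\}$ and a map $\phi$. If for every prior some learner has $\mathbb E\,\mathcal R_\phi(T)\le U$, then $V(K,T)\le U$.*

*Proof.* With binary rewards, there are finitely many such pairs and finitely many deterministic learners. By von Neumann's minimax theorem, one randomized learner has $\mathcal R_\phi(T)\le U$ for every $\phi$ and every binary adversary.

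For rewards in $[0,1]$, give this learner a Bernoulli variable with mean $g_t(I_t)$. This is equivalent to facing an adversary who rounds every coordinate of $g_t$ at random. The rounding is unbiased and, given $g_t$, independent of $I_t$. So $\mathcal R_\phi(T)$ is unchanged. ∎

Fix a prior. Define
$$\bar g_t=\mathbb E[g_t\mid\mathcal F_t],\qquad \delta_t(i,j)=\mathbb E[g_t(j)\mid\mathcal F_t,\ \phi(i)=j]-\bar g_t(j),\qquad F_t(i,j)=p_t(i)Q_t(i,j),$$
with $\delta_t(i,j)=0$ when $Q_t(i,j)=0$. Given $\mathcal F_t$, the arm $I_t$ is independent of $(g_t,\phi)$. Therefore
$$\mathbb E\,\mathcal R_\phi(T)=\mathbb E\sum_t\Big[\langle p_tQ_t-p_t,\bar g_t\rangle+\sum_{i,j}F_t(i,j)\delta_t(i,j)\Big]. \tag{3}$$

**Lemma B.2 (Information).** *For every arm $i$, stopping time $\nu$ and $a\in(0,1/2]$,*
$$\mathbb E\sum_{t=\nu}^T\sum_j\big(KQ_t(i,j)\big)^a\,p_t(j)\,\delta_t(i,j)^2\le\frac Ka\,\mathbb P(\nu\le T), \tag{4}$$
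$$\mathbb E\sum_{t=\nu}^T\sum_jQ_t(i,j)\,p_t(j)\,\delta_t(i,j)^2\le\log K\cdot\mathbb P(\nu\le T). \tag{5}$$

*Proof.* Condition on $\mathcal F_t$ and fix $j$ with $q=Q_t(i,j)>0$. Write $\delta=\delta_t(i,j)$. Whichever arm is played, $Q_{t+1}(i,j)$ has mean $q$. So no concave function of it increases in expectation.

Suppose $I_t=j$, which has probability $p_t(j)$. By Bayes' rule, $Q_{t+1}(i,j)=qZ$, where $Z$ is the likelihood ratio of two Bernoulli laws whose means differ by $\delta$. Thus $\mathbb EZ=1$ and $\mathbb E|Z-1|=2|\delta|$. By Cauchy–Schwarz,
$$2(1-\mathbb E\sqrt Z)=\mathbb E(\sqrt Z-1)^2\ge\frac{(\mathbb E|Z-1|)^2}{\mathbb E(\sqrt Z+1)^2}\ge\delta^2 .$$
Since $(1-z^a)/a$ is nonincreasing in $a$, we get $1-\mathbb EZ^a\ge a\delta^2$.

The potential $\sum_j(KQ_t(i,j))^a$ therefore drops in expectation by at least $a$ times the inner sum in (4). It always lies in $[0,K]$. Summing from time $\nu$ proves (4).

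For (5), use the entropy of row $i$, which lies in $[0,\log K]$. When $I_t=j$, its $j$-th term drops in expectation by $q\,\mathbb E[Z\log Z]$. By Pinsker's inequality this is at least $2q\delta^2$. ∎

**Lemma B.3 (Short Walks Reach Few Arms).** *For an integer $L\ge1$, let*
$$W_L=\sum_i\ \max_{t\le T,\ 0\le k<L}(uQ_t^k)(i).$$
*Then $\mathbb EW_L\le(\log K)^{3L}$.*

*Proof.* Fix a row $i$ and a stopping time $\nu$, and work on the event $\nu\le T$. Each entry $Q_t(i,j)$ is a martingale in $[0,1]$. By Doob's inequality, given $\mathcal F_\nu$, it reaches level $y$ at or after time $\nu$ with probability at most $\min\{1,Q_\nu(i,j)/y\}$. Integrating over $y\in[0,1]$ gives
$$\mathbb E\Big[\sum_j\max_{\nu\le t\le T}Q_t(i,j)\ \Big|\ \mathcal F_\nu\Big]\le\sum_jQ_\nu(i,j)\Big(1+\log\frac1{Q_\nu(i,j)}\Big)\le1+\log K. \tag{6}$$

Let $H_t=\sum_j\max_{t'\le t}Q_{t'}(i,j)$, with $H_0=0$, and let $\beta=2(1+\log K)$. For an integer $k\ge0$, take $\nu$ to be the first $t\ge1$ with $H_t\ge k\beta$. Then $H_{\nu-1}\le k\beta$. So $H_T\ge(k+1)\beta$ forces the sum on the left of (6) to be at least $\beta$. By Markov's inequality,
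$$\mathbb P\big(H_T\ge(k+1)\beta\big)\le\tfrac12\,\mathbb P(H_T\ge k\beta).$$
Iterating $\lceil2\log_2K\rceil$ times gives $\mathbb P(H_T>\Lambda)\le K^{-2}$, where $\Lambda=\log^3K$.

Let $\bar Q$ be the entrywise maximum of $Q_1,\dots,Q_T$. With probability at least $1-1/K$, all its row sums are at most $\Lambda$. In that case
$$W_L\le\sum_{k<L}\|u\bar Q^k\|_1\le\sum_{k<L}\Lambda^k\le\Lambda^L-1.$$
Since $W_L\le K$ always, the lemma follows. ∎

### B.2 Proof of Theorem 4.1

By Lemma B.1 it suffices to bound (3) in each mode.

**Short mode.** Let $L=\lfloor\log(T/K)/(5\log\log K)\rfloor$. If $L=0$, the trivial bound $T$ is $O(r_1)$. Otherwise $p_tQ_t-p_t=(uQ_t^L-u)/L$, so the first term of (3) contributes at most $T/L$.

Since $p_t(j)\ge1/(LK)$, we have $\sum_{i,j}F_t(i,j)/p_t(j)\le LK$. Next apply (5) with $\nu$ the first time that $p_t(i)>y$. Integrating over $y\in[0,1]$ and summing over $i$ gives
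$$\mathbb E\sum_{t,i,j}F_t(i,j)p_t(j)\delta_t(i,j)^2\le\log K\cdot\mathbb E\sum_i\max_tp_t(i)\le\log K\cdot\mathbb EW_L .$$
By Cauchy–Schwarz and Lemma B.3, the second term of (3) is at most $\sqrt{TLK(\log K)^{3L+1}}$. This is at most $T/L$, because
$$L^3(\log K)^{3L+1}\le(\log K)^{5L}\le T/K.$$
The regret is thus at most $2T/L=O(r_1)$.

**Long mode.** The first term of (3) now vanishes. Drop the index $t$ and consider only pairs with $F_{ij}>0$. Stationarity gives $\sum_iF_{ij}=p_j$, and in particular $F_{ij}\le p_j$. For a set $\mathcal S$ of pairs, define
$$\Gamma_a(\mathcal S)=\sum_{(i,j)\in\mathcal S}\frac{F_{ij}^2}{p_j(KQ_{ij})^a}.$$
For any sets $\mathcal S_t$, Cauchy–Schwarz gives
$$\mathbb E\sum_t\sum_{\mathcal S_t}F_{ij}\delta_{ij}\le\Big(\mathbb E\sum_t\Gamma_a(\mathcal S_t)\Big)^{1/2}\Big(\mathbb E\sum_t\sum_{\mathcal S_t}(KQ_{ij})^ap_j\delta_{ij}^2\Big)^{1/2}. \tag{7}$$
By (4), the last expectation is at most $K^2/a$.

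Set $\theta=1/\log K$ and $L=\lfloor\log K/(12\log\log K)\rfloor$. Call a pair *critical* if
$$KQ_{ij}\le\theta^{-2}\qquad\text{and}\qquad F_{ij}>\theta^2(p_j+1/K).$$
Every critical pair satisfies
$$p_i>\theta^4,\qquad p_j<\theta^{-4}/K,\qquad KQ_{ij}>\theta^2. \tag{8}$$
Call arm $i$ a *hub* at time $t$ if $(uQ_{t'}^k)(i)\ge K^{-1/2}$ for some $t'\le t$ and $0\le k<L$. By Lemma B.3, the expected number of hubs at time $T$ is at most $K^{1/2}\,\mathbb EW_L\le K^{3/4}$. We split the pairs into three regions.

*Region 1: pairs that are not critical.* Use $a=1/2$. Each such pair falls under one of three cases.

- If $KQ_{ij}>\theta^{-2}$, its term in $\Gamma_{1/2}$ is at most $\theta F_{ij}$. These terms sum to at most $\theta$.
- If $KQ_{ij}\le\theta^2$, its term is at most $p_i\sqrt{KQ_{ij}}/K\le\theta p_i/K$. These sum to at most $\theta$.
- Otherwise $KQ_{ij}>\theta^2$ and $F_{ij}\le\theta^2(p_j+1/K)$. Its term is at most $\theta(F_{ij}/p_j)(p_j+1/K)$. These sum to at most $2\theta$.

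By (7), this region contributes at most $\sqrt{4\theta T\cdot2K^2}=K\sqrt{8T/\log K}$.

*Region 2: critical pairs $(i,j)$ where $i$ is a hub.* Use $a=1/2$ again. For any set of pairs, $\Gamma_{1/2}\le\sum_{i,j}p_i\sqrt{Q_{ij}/K}\le1$. Apply (4) with $\nu$ the time at which $i$ becomes a hub, and sum over $i$. The last expectation in (7) is then at most $2K\cdot K^{3/4}$. This region contributes $O(K^{7/8}\sqrt T)$.

*Region 3: critical pairs $(i,j)$ where $i$ is not a hub.* Fix a round, and let $f$ be the sum of $F_{ij}$ over this region. We claim that $f\le2/L$.

Let $Y_0,\dots,Y_L$ be a Markov chain with transition matrix $Q$ and initial law $p$. For $0\le k<L$, let $E_k$ be the event that $(Y_k,Y_{k+1})$ lies in the region. By stationarity, $\mathbb P(E_k)=f$.

Suppose $E_k$ and $E_{k'}$ both occur, with $k<k'$. By (8), $Y_{k+1}$ is an arm $j$ with $p_j<\theta^{-4}u(j)$. Also, $Y_{k'}$ lies in the set $X$ of non-hubs $i$ with $p_i>\theta^4$, and $|X|\le\theta^{-4}$. Hence
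$$\mathbb P(E_k\cap E_{k'})\le\theta^{-4}\sum_{i\in X}(uQ^{k'-k-1})(i)\le\theta^{-8}K^{-1/2}.$$
Bonferroni's inequality gives $Lf\le1+L^2\theta^{-8}K^{-1/2}\le2$, proving the claim.

Now take $a=1/\log\log K$. By (8), $(KQ_{ij})^{-a}\le\theta^{-2a}=e^2$, so $\Gamma_a\le e^2f\le2e^2/L$. By (7), this region contributes at most
$$\sqrt{\frac{2e^2T}L\cdot K^2\log\log K}=O(r_2).$$
The first two regions also contribute $O(r_2)$, which completes the proof. ∎

## C Appendix for Section 5

We use the construction of Sec. 3 with $1/\varepsilon$ an integer. For an integer $s\ge1$, set
$$\kappa=\lfloor K/10^4\rfloor,\qquad \Delta=\frac1{10\sqrt s},\qquad M=s\kappa,\qquad\tau=M/\varepsilon .$$
We modify the construction in one of two ways.

- **Adaptive adversary.** Once the current prize has been played $s$ times in a phase, the remaining rounds of that phase are void.
- **Oblivious adversary.** Take $R=1$, so that no phase is void, and draw the $n$ prizes without replacement. For each prize $j$, toss an independent coin. Set $\phi(j)$ to the root with probability $\varepsilon$, and to $j$ otherwise. These coins do not affect the rewards.

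Lemma 3.3 holds for both adversaries, as noted after its proof.

In the next two lemmas, fix a phase that starts live, and call its prize $J$. Condition on the play before this phase and on all exposed variables other than $J$. Then $J$ is uniform on a set $P$ of at least $3K/8$ arms. This set is the pool, with the earlier prizes removed in the oblivious case.

**Lemma C.1.** *Let $\mathcal E$ be the event that at least $s$ of the first $13M$ plays of arms of $P$ in the phase are plays of $J$. (If there are fewer than $13M$ such plays, all are counted.) Then $\mathbb P(\mathcal E)\le1/8$.*

*Proof.* For $j\in P$, define $\mathcal E_j$ in the same way with $j$ in place of $J$. Let $\mathbb P_0$ be the law of the phase when all pool arms have mean $1/2$ and no round is voided. At most $13M/s$ of the events $\mathcal E_j$ can occur together, so $\sum_j\mathbb P_0(\mathcal E_j)\le13\kappa$.

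Generate the observations from each pool arm by reading successive entries of an i.i.d. sequence. The event $\mathcal E_j$ is decided no later than the $s$-th play of $j$. So it depends on the sequence of arm $j$ only through the first $s$ entries, and when $J=j$ it is unaffected by voiding.

The likelihood ratio of these entries, for $J=j$ against $\mathbb P_0$, has second moment $(1+64\Delta^2)^s\le e^{0.64}<2$. By Cauchy–Schwarz, $\mathbb P(\mathcal E\mid J=j)\le\sqrt{2\,\mathbb P_0(\mathcal E_j)}$. Averaging over $j$ and using concavity gives $\mathbb P(\mathcal E)\le\sqrt{26\kappa/|P|}\le1/8$. ∎

**Lemma C.2.** *For either adversary, the expected sum of $\mathrm{gain}_t$ over the live rounds of the phase is at least $M/4$.*

*Proof.* Let $N_J$ be the number of live plays of $J$ in the phase.

*Adaptive case.* Let $\tau'$ be the number of live rounds, and $N$ the number of pool plays among them. A pool play has gain $1-4\cdot\mathbb 1\{I_t=J\}$, and $N_J\le s$. By Lemma 3.3, the expected total gain is at least
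$$\mathbb E\big[\varepsilon(\tau'-N)+N\big]-4s.$$
The bracket is nonnegative. If $\mathcal E$ fails, then either $N_J<s$, so that $\tau'=\tau$, or $N\ge13M$. In both cases the bracket is at least $M$. The expected total gain is therefore at least $7M/8-4s\ge M/4$.

*Oblivious case.* Given $\mathcal G_t$, playing an earlier prize has expected gain $\varepsilon$, and playing $J$ has expected gain $-3\varepsilon$. An arm of $P\setminus\{J\}$ becomes a prize later with probability at most $n/(m-n)\le1/3$. Playing it thus has expected gain at least $2/3\ge\varepsilon+1/3$.

Let $N'$ count the plays of $P\setminus\{J\}$. Together with Lemma 3.3, these bounds show that the expected total gain is at least
$$M+\mathbb E\big[N'/3-4\varepsilon N_J\big].$$
The bracket is always at least $-4\varepsilon\tau=-4M$. If $\mathcal E$ fails, then either $N_J<s$ or $N'\ge13M-s\ge12M$. In both cases the bracket is at least $-s$. The expected total gain is therefore at least $M-M/2-s\ge M/4$. ∎

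**Proof of Theorem 5.1.** Each phase starts live with probability at least $1-\sum_{r\ge1}4^{-r}=2/3$. Suppose the schedule fits in the horizon, that is, $nR\tau\le T$. Then (1) and Lemma C.2 give swap regret at least
$$\frac23\,nR\cdot\frac{\Delta M}4=\frac{nR\kappa\sqrt s}{60}. \tag{9}$$

It remains to choose the parameters. Let
$$\bar D=\Big\lceil11C_0\Big(1+\frac{\log\min\{T/K,K\}}{\log\log K}\Big)\Big\rceil,\qquad\varepsilon=\frac1{4\bar D},\qquad x=\frac{\varepsilon T}{R\kappa},$$
where $R=\lfloor\log_4(4\bar D)\rfloor$ in the adaptive case and $R=1$ in the oblivious case.

If $x<2$, then $T/K=O(\bar D^2)=O\big((1+\log(T/K))^2\big)$, which forces $T=O(K)$. The external regret bound of [ACFS02] then gives $\Omega(T)$. This suffices, since $r_1\le T$.

If $x\ge2$, take $n=\min\{\lfloor x\rfloor,\lfloor c_0K\rfloor\}$ and $s=\lfloor x/n\rfloor$. Then $n\le10^4\min\{T/K,K\}$, so Lemma 3.2 gives $D\le\bar D$, and $\varepsilon$ is admissible. Also $x/2\le ns\le x$, so $nR\tau\le T$. Since $n\sqrt s\ge\sqrt{nx/2}$ and $n=\Omega(\min\{x,K\})$, the bound (9) is
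$$\Omega\big(R\kappa\min\{x,\sqrt{Kx}\}\big)=\Omega\big(\min\{\varepsilon T,\ K\sqrt{\varepsilon RT}\}\big).$$

By the definition of $\bar D$, we have $\varepsilon T=\Omega(r_1)$ and $\bar D=O(\log K/\log\log K)$.

In the oblivious case, $\varepsilon R=\Omega(\log\log K/\log K)$. Hence $K\sqrt{\varepsilon RT}=\Omega(r_2/\sqrt{\log\log K})$.

In the adaptive case, $\varepsilon R=\Omega(\log(4\bar D)/\bar D)$. The function $\log(4y)/y$ is decreasing for $y\ge1$, so $\varepsilon R=\Omega\big((\log\log K)^2/\log K\big)$. Hence $K\sqrt{\varepsilon RT}=\Omega(r_2)$. ∎
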